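\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{cond}[theo]{Condition}
\numberwithin{equation}{section}

\def\G{\mathbf G}\def\L{\mathbf L}\def\S{\mathbf S}\def\T{\mathbf T}
\def\B{\mathbf B}\def\P{\mathbf P}\def\U{\mathbf U}\def\Y{\mathbf Y}
\def\H{\mathcal H}\def\A{\mathcal A}\def\C{\mathcal C}\def\F{\mathcal F}
\def\R{\mathcal R}\def\Gal{\mathcal G}\def\Br{\mathfrak B}\def\a{\mathfrak a}
\def\Ql{\mathbb Q_\ell}\def\Qb{\overline{\mathbb Q}_\ell}\def\Zl{\mathbb Z_\ell}
\def\irr{{\rm Irr}}\def\Hom{{\rm Hom}}\def\End{{\rm End}}\def\ch{{\rm ch}}
\def\reg{{\rm reg}}\def\re{{\rm Re}\,}\def\Cl{{\rm Cl}}\def\Lef{{\rm Lef}}
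\def\wt{\widetilde}\def\wh{\widehat}

\title{\bf Braid group actions on $e$-Harish-Chandra series\\ and the McKay--Navarro Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the McKay--Navarro Conjecture for all finite groups and all primes $\ell\geq17$. The main step is a uniform verification of its inductive condition for groups of Lie type in odd non-defining characteristic, with three families excepted when $\ell=3$. For this we show that the endomorphisms of the cohomology of the Deligne--Lusztig variety attached to a Sylow $\Phi_e$-torus come from a braid group and satisfy Hecke relations congruent to those of the relative Weyl group. An $\ell$-adic deformation then gives a character bijection compatible with automorphisms, Galois action and Clifford theory.
\end{abstract}

\tableofcontents

\section{Introduction}

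Let $\ell$ be a prime. The McKay Conjecture, now a theorem of Cabanes and Sp\"ath \cite{CS}, says that a finite group and the normaliser of a Sylow $\ell$-subgroup have equally many irreducible characters of degree prime to $\ell$. Navarro \cite{Nav} predicted that these two sets of characters also have the same $\ell$-adic arithmetic. We let characters take values in $\Qb$ and put $\Gal:={\rm Gal}(\Qb/\Ql)$.

\begin{conj*}[McKay--Navarro]
If $Q$ is a Sylow $\ell$-subgroup of a finite group $G$, then there is a $\Gal$-equivariant bijection $\irr_{\ell'}(G)\to\irr_{\ell'}(N_G(Q))$.
\end{conj*}

This was proved for $\ell$-solvable groups by Turull \cite{Tur08} and for alternating groups by Brunat and Nath \cite{BN}. Navarro, Sp\"ath and Vallejo \cite{NSV} reduced it to an inductive condition on simple groups. That condition was verified for $\ell=2$ by Ruhstorfer and Schaeffer Fry \cite{RSF}, in defining characteristic by Ruhstorfer and Johansson \cite{Ruh,Joh1}, and for the Suzuki and Ree groups by Johansson \cite{Joh2}. To our knowledge the conjecture was not known for any odd prime.

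\subsection{The McKay--Navarro Conjecture}

\begin{theoA}\label{A}
The McKay--Navarro Conjecture holds for every finite group and every prime $\ell\geq17$. For $5\leq\ell\leq13$ it holds for every finite group which involves no sporadic group, no simple group with an exceptional Schur multiplier, and not the Tits group.
\end{theoA}

The proof uses the classification of finite simple groups. Its main part is the following case, which we treat without separating the Lie types.

\begin{theoA}\label{B}
Let $\G$ be simple and simply connected, with a Frobenius endomorphism $F$ over $\mathbb F_q$, and suppose that $\G^F$ is the universal covering group of a non-abelian simple group $S$. Let $\ell\nmid q$ be an odd prime dividing $|S|$. If $\ell=3$, exclude ${\rm SL}_3(q)$ with $q\equiv4,7$, ${\rm SU}_3(q)$ with $q\equiv2,5$, and $G_2(q)$ with $q\equiv2,4,5,7\pmod 9$. Then $S$ satisfies the inductive McKay--Navarro condition for $\ell$.
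\end{theoA}

We do not obtain the whole conjecture. For each odd $\ell\leq13$ a finite list of simple groups remains, together with the three families above when $\ell=3$.

\subsection{$e$-Harish-Chandra series and braid groups}

Let $e$ be the order of $q$ modulo $\ell$. Rossi \cite[Parametrisation B]{Ros} proposed that the inductive conditions for finite reductive groups are explained by bijections
\[\mathcal E\big(\G^F,(\L,\lambda)\big)\to\irr\big(N_\G(\L)^F\mid\lambda\big),\]
one for each $e$-cuspidal pair, compatible with automorphisms and Clifford theory. Such bijections are usually assembled from Jordan decomposition and explicit character extensions, which makes it hard to control automorphisms and Galois action together. We construct the bijection geometrically, for $\L$ the centraliser of a Sylow $\Phi_e$-torus and for characters of degree prime to $\ell$. The compatibilities we need then follow from a uniqueness statement. We do not consider the condition on blocks in \cite{Ros}.

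Put $W:=N_\G(\L)^F/\L^F$ and let $\ell^a$ be the $\ell$-part of $q^e-1$. Let $M_\lambda$ be the part of the total cohomology of a suitable Deligne--Lusztig variety that belongs to $\lambda\in\irr(\L^F)$ (see Section \ref{sec:end}).

\begin{theoA}\label{C}
Let $\G$ be connected reductive and $\ell\nmid q$ odd. Suppose that $\lambda$ has degree prime to $\ell$ and extends to its stabiliser in $N_\G(\L)^F$. Then $\End_{\G^F}(M_\lambda)$ has dimension $|W_\lambda|$ and is spanned by braid operators. These satisfy Hecke relations congruent modulo $\ell^a$ to those of $W_\lambda$.
\end{theoA}

For unipotent characters, a cyclotomic Hecke algebra of endomorphisms was predicted by Brou\'e and Malle \cite{BM93}, and the braid operators are due to Brou\'e--Michel \cite{BMi} and Digne--Michel \cite{DM}. The disjointness of cohomology groups predicted there, for varieties attached to roots of the full twist, is the subject of a recent preprint of Eteve \cite{Ete}. We need parabolic varieties and arbitrary Lusztig series, and we give an independent argument.

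That argument bounds the endomorphism algebra by mutating the Bruhat decomposition of the Hecke category along the braid traced by the numbers $\langle x,vy\rangle$, for $v$ in the Weyl group. These are the critical values of a Lefschetz fibration on an adjoint orbit \cite{GGS}. The idea of mutating along critical values comes from Picard--Lefschetz theory and Stokes matrices, and our orthogonality statement for colliding values is modelled on \cite{CDG}. These works serve only as a guide.

\subsection{Reader's guide}

Section \ref{sec:prelim} recalls the inductive condition and constructs the braid group action. Section \ref{sec:mut} concerns the Hecke category. Only Proposition \ref{prop:eigen} from it is used later, to prove Theorem \ref{C} in Section \ref{sec:end}. Section \ref{sec:def} contains the deformation argument and the proof of Theorem \ref{B}. In Section \ref{sec:rest} we treat the other simple groups and deduce Theorem \ref{A}.

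\section{Preliminaries}\label{sec:prelim}

\subsection{The inductive condition}

Let $X$ be the universal covering group of a non-abelian simple group, $Q$ a Sylow $\ell$-subgroup of $X$ and $\Gamma:={\rm Aut}(X)_Q$. For a $\Gamma$-stable subgroup $N\geq N_X(Q)$ put $\wh X:=X\rtimes\Gamma$, $\wh N:=N\rtimes\Gamma$ and $C:=C_{\wh X}(X)\leq\wh N$. Written out, \cite[Definitions 1.5 and 3.1]{NSV} is the following.

\begin{cond}\label{cond}
For some such $N<X$ there is a $\Gamma\times\Gal$-equivariant bijection $\irr_{\ell'}(X)\to\irr_{\ell'}(N)$. Moreover, if $\chi\mapsto\psi$, there are projective representations $\mathcal P$ of $\wh X_\chi$ and $\mathcal P'$ of $\wh N_\psi$, associated with $\chi$ and $\psi$, such that:
\begin{enumerate}
\item[(i)] their factor sets take values in roots of unity and agree on $\wh X_\chi/X=\wh N_\psi/N$;
\item[(ii)] each $c\in C$ acts by the same scalar in both;
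\item[(iii)] if $s\in(\wh N\times\Gal)_\psi$ and $\mathcal P'^s$ is similar to $\mu\mathcal P'$, for a function $\mu$ on $\wh N_\psi/N$, then $\mathcal P^s$ is similar to $\mu\mathcal P$.
\end{enumerate}
\end{cond}

By (i), both representations can be realised over a cyclotomic field, as is required in \cite{NSV}. By \cite[Theorem A]{NSV}, the conjecture holds for a group if Condition \ref{cond} holds for all non-abelian simple groups of order divisible by $\ell$ involved in it.

A representation $\mathcal P'$ whose factor set takes values in roots of unity always exists. It therefore suffices to give a rule $\mathcal P'\mapsto\mathcal P$ on similarity classes that preserves factor sets and the scalars on $C$, and commutes with $\wh N\times\Gal$ and with multiplication by functions $\mu$. We call such a rule \emph{natural}.

\subsection{Sylow tori}

Until the end of Section \ref{sec:def}, $\G$ is connected reductive with a Frobenius endomorphism $F$ over $\mathbb F_q$, where $q=p^f$, and $\ell\neq p$ is odd. Define $e$ and $a$ as above. Since $p^{f_{\ell'}e}\equiv1\pmod\ell$, we have
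\begin{equation}\label{eq:af}
a\geq1+v_\ell(f).
\end{equation}
Let $\S$ be a Sylow $\Phi_e$-torus \cite{BM92} and put
\[\L:=C_\G(\S),\quad G:=\G^F,\quad L:=\L^F,\quad N:=N_\G(\S)^F,\quad W:=N/L.\]
On the cocharacter group $Y(\T)$ of an $F$-stable torus, $F$ acts as $q\phi$ with $\phi$ of finite order. Put $\omega:=2\pi/e$ and $\zeta:=\exp(i\omega)$, and let $V$ be the $\zeta$-eigenspace of $\phi$ on $Y(\S)\otimes\mathbb C$.

The roots of $\G$ outside $\L$ cut out a set $\mathfrak H$ of hyperplanes of $V$, with complement $V^\reg$. The group $W$ acts faithfully on $V$, by matrices over $\mathbb Q(\zeta)$, and freely on $V^\reg$. For $H\in\mathfrak H$ let $\L_H$ be the Levi subgroup whose roots vanish on $H$. Its relative Weyl group $W_H$ is the pointwise stabiliser of $H$, and it is non-trivial by \cite{LS}. It is cyclic of order dividing ${\rm lcm}(2,e)$, which is prime to $\ell$.

Let $Z$ be the Sylow $\ell$-subgroup of $\S^F$.

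\begin{lem}\label{lem:Z}
If $1\neq w\in W$, then $|[Z,w]|\geq\ell^a$. If $\alpha$ is a root outside $\L$, then $|\alpha(Z)|=\ell^a$.
\end{lem}

\begin{proof}
As $e\mid\ell-1$, the lattice $Y(\S)\otimes\Zl$ is a sum of $\phi$-eigenlattices, and $Z$ is the reduction modulo $\ell^a$ of one of them. The group $W$ acts faithfully on this lattice, hence on its reduction modulo the odd prime $\ell$. This gives the first claim, and shows that $W$ acts faithfully on $\Omega_1(Z)$. If $\alpha$ were trivial on $\Omega_1(Z)$, then $C^\circ_\G(\Omega_1(Z))$ would have a root outside $\L$. Its relative Weyl group would then be non-trivial and would centralise $\Omega_1(Z)$, a contradiction.
\end{proof}

\subsection{A local system of Deligne--Lusztig varieties}\label{sec:Y}

We replace varieties by their perfections. This does not change \'etale cohomology and makes $F$ invertible.

Let $x\in V^\reg$. Call $s\in\mathbb R$ generic if no root outside $\L$ vanishes on $\re(\exp(is)x)$. In that case let $\U_s$ be generated by the root subgroups for the roots that are positive on this vector. Then $F(\U_s)=\U_{s+\omega}$. Define $\Y_x$ to be the set of families $(y_s)$, indexed by the generic $s$, such that
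\[y_s\in\G/\U_s,\qquad y_s\cap y_{s'}\neq\emptyset\ \text{ if }|s-s'|\leq\pi,\qquad y_{s+\omega}=F(y_s).\]
If $s<s'<s''\leq s+\pi$, each root changes sign at most once on $[s,s'']$. Hence $\U_s\cap\U_{s''}\leq\U_{s'}=(\U_{s'}\cap\U_s)(\U_{s'}\cap\U_{s''})$. So $y_s$ meets $y_{s''}$ if and only if some $y_{s'}$ meets both, and this $y_{s'}$ is unique.

Thus, for any subdivision $s_0<\dots<s_r=s_0+\omega$ with steps at most $\pi$, the set $\Y_x$ is the generalised Deligne--Lusztig variety of sequences $(y_{s_0},\dots,y_{s_r})$ in which neighbours meet and $y_{s_r}=F(y_{s_0})$ (compare \cite{BDR,DM}). For $e>1$ we may take $r=1$, which gives the usual variety $\{g\U\mid g^{-1}F(g)\in\U F(\U)\}$.

A subdivision for $x$ also serves, with the same groups $\U_{s_j}$, for all points near $x$. The resulting identifications are compatible with refinement, so the $\Y_x$ form a local system on $V^\reg$. Transport along the rotation
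\[\rho_x(s):=\exp(is)x\qquad(0\leq s\leq\omega)\]
is the shift of the index by $\omega$, that is, $F$. The group $G$ acts on $\Y_x$ from the left, and $n\in N$ gives an isomorphism $\Y_x\to\Y_{nx}$, $y\mapsto yn^{-1}$. Both commute with transport.

Fix $x_0\in V^\reg$ and put $\Y:=\Y_{x_0}$ and $\Pi:=\pi_1(V^\reg,x_0)$. Let $\Br$ be the group of pairs $(n,\gamma)$, with $n\in N$ and $\gamma$ a homotopy class of paths from $x_0$ to $nx_0$. It is an extension of $N$ by $\Pi$, in which $L\times\Pi$ is the preimage of $L$. The group $G\times\Br$ acts on $\Y$, and hence on
\[M:=\bigoplus_iH^i_c(\Y,\Qb).\]

The definition of $\Y_x$ also makes sense for $x\in V\setminus V^\reg$, with $\L$ replaced by the Levi subgroup whose roots vanish on $x$. Let $x=x_H+\varepsilon x'$, with $x_H$ a general point of $H\in\mathfrak H$, $x'\notin H$ and $\varepsilon$ small. Termwise multiplication of families gives the usual transitivity isomorphism
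\begin{equation}\label{eq:trans}
\Y^\G_{x_H}\times_{\L_H^F}\Y^{\L_H}_{x'}\simeq\Y^\G_x .
\end{equation}
It commutes with transport in $x'$. So the local monodromy around $H$ is the monodromy for $\L_H$, acting on the second factor.

\section{Mutations in the Hecke category}\label{sec:mut}

\subsection{The Hecke category}

Fix an $F$-stable maximal torus $\T$ of $\L$, with Weyl groups $W_\L\leq W_\G$. In this section all Borel and parabolic subgroups contain $\T$. For a Borel subgroup $\B=\U_\B\T$, let $\wt\B:=\U_\B\rtimes\T$ map to $\B$ by the $|G|_{p'}$-th power map on $\T$. Put
\[\H(\B_1,\B_2):=D^b_c(\wt\B_1\backslash\G/\wt\B_2,\Qb),\qquad\H:=\bigoplus_{\B_1,\B_2}\H(\B_1,\B_2).\]
This is a sum of monodromic Hecke categories \cite{LY}. Convolution is denoted by $*$, and is zero unless the middle Borel subgroups agree.

Let $\Delta(\B_1,\B_2)$ and $\nabla(\B_1,\B_2)$ be the $!$- and $*$-direct images of the constant sheaf on the classifying stack of $(\U_{\B_1}\cap\U_{\B_2})\rtimes\T$, shifted so as to be perverse. They are extensions from the cell $\B_1\B_2$. For $w\in W_\G$, let $\delta_w$ be the sum over all $\B$ of the corresponding objects of $\H({}^w\B,\B)$ on the closed cell $\dot w\B$. We use the following standard facts (see \cite[Section 3]{LY}).
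\begin{itemize}
\item If $\B_1\cap\B_3\leq\B_2$, then $\Delta(\B_1,\B_2)*\Delta(\B_2,\B_3)\simeq\Delta(\B_1,\B_3)$, and likewise for $\nabla$. The inverse of $\Delta(\B_1,\B_2)$ is $\nabla(\B_2,\B_1)$. The $\delta_w$ multiply as in $W_\G$.
\item The objects $\Delta(\B_1,\B_2)*\delta_w$ generate $\H$ as a thick subcategory. Every object has left and right duals. Verdier duality commutes with convolution.
\end{itemize}
For a parabolic subgroup $\P=\L\U$, we identify the Hecke category $\H_\L$ of $\L$ with the objects supported on $\P$ whose two Borel subgroups lie in $\P$. If $\P'=\L\U'$, put $\Delta(\P,\P'):=\bigoplus_{\B_\L}\Delta(\B_\L\U,\B_\L\U')$. This object commutes with $\H_\L$, since both products are the direct image of the same sheaf on $\L(\U\cap\U')$.

Put $\a:=Y(Z^\circ(\L))\otimes\mathbb C\supseteq V$, and let $\a^\reg$ be the subset on which no root outside $\L$ vanishes. A point $x$ with $\re x\in\a^\reg$ defines a parabolic subgroup $\P_x=\L\U_x$.

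A path $\gamma$ in $\a^\reg$ between two such points defines an invertible object $\Delta_\gamma$ as follows. Translate $\gamma$ by a small general real vector. Whenever its real part crosses a wall $\alpha=0$ from $\B$ to $\B'$, multiply on the left by $\Delta(\B',\B)$ if $\alpha(\gamma)$ turns anticlockwise, and by $\nabla(\B',\B)$ otherwise. Finally, sum over the Borel subgroups of $\L$. By the braid relations and \cite{Del}, $\Delta_\gamma$ depends only on the homotopy class of $\gamma$. If each root crosses the imaginary axis at most once, and anticlockwise, then $\Delta_\gamma=\Delta(\P_{\gamma(1)},\P_{\gamma(0)})$. Such paths generate the fundamental groupoid, so every $\Delta_\gamma$ commutes with $\H_\L$.

For a pair $\mathbf p=(x,y)$ of such points, let $\C(\mathbf p)$ be the sum of the $\H(\B_1,\B_2)$ with $\B_1\leq\P_x$ and $\B_2\leq\P_y$. The category $\H_\L$ acts on it from both sides. A path $\gamma=(\gamma_1,\gamma_2)$ gives a \emph{transport} equivalence
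\[X\mapsto\Delta_{\gamma_1}*X*\Delta_{\gamma_2}^{-1},\]
which commutes with both actions.

\subsection{Systems}

Choose a scalar product on $Y(\T)\otimes\mathbb R$ invariant under $W_\G$ and $\phi$, and extend it to a Hermitian product. For $v\in W_\G$ the function
\[z_v(x,y):=\langle x,vy\rangle\]
on $\a\times\a$ depends only on $W_\L vW_\L$. Let $(z_i)_{i\in I}$ be the distinct functions among these, and let $\Omega\subseteq\a^\reg\times\a^\reg$ be the set where their values are distinct. It is the complement of a hypersurface in the coordinates $(x,\bar y)$. Call $\mathbf p\in\Omega$ \emph{generic} if $\re x,\re y\in\a^\reg$ and the $z_i(\mathbf p)$ have distinct real parts.

In a semiorthogonal decomposition, morphisms from later to earlier components vanish. A \emph{basis} of a subcategory of $\C(\mathbf p)$ is a sequence of objects $E_j$, each lying in a single summand $\H(\B,\B_j\U_y)$, with the following property. The functors $c\mapsto E_j*c$ on $\bigoplus_{\B'}\H_\L(\B_j,\B')$ are fully faithful, and their images form a semiorthogonal decomposition of the subcategory. Each such functor has both adjoints, because $E_j$ has duals and $\P_y$ is closed in $\G$. So a subcategory with a basis is admissible.

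\begin{defin}
A \emph{system} at a generic point $\mathbf p$ consists of the following data.
\begin{enumerate}
\item[(i)] Subcategories $\A_v\subseteq\C(\mathbf p)$, indexed by $W_\L\backslash W_\G/W_\L$, stable under both actions and each having a basis. Those with the same function $z_v$ are mutually orthogonal. Ordered by decreasing $\re z_v(\mathbf p)$, they form a semiorthogonal decomposition.
\item[(ii)] For each $v$ normalising $W_\L$, an object $E_v$ whose summands, one for each Borel subgroup of $\L$, form a basis of $\A_v$. They satisfy $E_{vm}\simeq E_v*\delta_m$ for $m\in W_\L$, and $c*E_v\simeq E_v*(\delta_v^{-1}*c*\delta_v)$ for $c\in\H_\L$.
\end{enumerate}
\end{defin}

For real $x$ and $y$, regular or not, we have
\begin{equation}\label{eq:closure}
z_{v'}(x,y)>z_v(x,y)\quad\text{if $\P_x\dot v'\P_y$ lies in the boundary of $\P_x\dot v\P_y$.}
\end{equation}
Indeed, a downward step $w\mapsto s_\alpha w$ in the Bruhat order changes $z_w$ by $-\alpha(x)\langle\alpha^\vee,wy\rangle\geq0$, and this vanishes only if the double coset does not change.

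Hence at a real point of $\Omega$ there is a \emph{standard system}. Here $\A_v$ consists of the extensions by zero from $\P_x\dot v\P_y$, and $E_v:=\Delta(\P_x,\P_{vy})*\delta_v$. The standard objects of the minimal cells in the cosets $wW_\L\subseteq W_\L vW_\L$ form a basis of $\A_v$. Any standard object of a cell in the double coset generates $\A_v$ under the two actions.

Recall that the left mutation of $X$ through an admissible subcategory $\A$ is the object $X'$, with a map $X\to X'$, such that the cone lies in $\A$ and $\Hom(\A,X')=0$. Right mutation is defined dually. Mutations of adjacent components are equivalences and satisfy the braid relations \cite{BK}. They commute with any exact functor preserving the components, so they commute with the actions of $\H_\L$ and take bases to bases.

Let $\gamma$ be a path in $\Omega$ between generic points. The $z_i$ trace a braid. Suppose that $\re(z_i-z_j)$ passes from positive to negative. If $z_i-z_j$ turns anticlockwise, mutate the $j$-th component to the left through the $i$-th. Otherwise mutate the $i$-th component to the right through the $j$-th. At the end, apply transport along $\gamma$. This defines an operation $\Theta_\gamma$ on isomorphism classes of systems. It depends only on the homotopy class of $\gamma$ and is compatible with composition of paths.

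\subsection{Monodromy}

\begin{lem}\label{lem:wall}
Let $y$ be real, and let $x_*$ be a real point lying on exactly one of the hyperplanes removed from the fibre of $\Omega$ over $y$. Let $\xi$ be a small real vector transversal to that hyperplane, and put $\gamma(s):=(x_*+\exp(i\pi s)\xi,y)$ for $0\leq s\leq1$. Then $\Theta_\gamma$ takes the standard system to the standard system.
\end{lem}

\begin{proof}
Put $x_\pm:=x_*\pm\xi$ and $\P':=\P_{x_*}$, and let $\L'\geq\L$ be the Levi complement of $\P'$ containing $\T$. A \emph{cluster} is the set of all double cosets with a given value $z_v(x_*,y)$. The braid of $\gamma$ is the anticlockwise half twist on each cluster. So each $\A_v$ is mutated to the left through its predecessors in its cluster.

Fix $v$, a regular real vector $\kappa$ and a sufficiently small $\varepsilon>0$. Let $\B_\pm$ and $\B_2$ be the Borel subgroups defined by the vectors
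\[x_\pm+\varepsilon vy+\varepsilon^2\kappa\qquad\text{and}\qquad vy+\varepsilon x_++\varepsilon^2\kappa .\]
The objects $\Delta(\B_\pm,\B_2)*\delta_v$ generate the standard subcategories $\A_v$ at the two ends of $\gamma$. If $v$ normalises $W_\L$, they run through the summands of $E_v$ as $\kappa$ varies. It therefore suffices to show that the mutation of $X:=\Delta(\B_+,\B_2)*\delta_v$ is
\[X':=\nabla(\B_+,\B_-)*\Delta(\B_-,\B_2)*\delta_v .\]

Let $\B_3\leq\P'$ be the Borel subgroup with $\B_3\cap\L'=\B_2\cap\L'$. It lies between $\B_\pm$ and $\B_2$. It also lies between $\B_+$ and $\B_-$, because it agrees with both on the roots of $\L$ and on the roots outside $\L'$. Hence
\[X\simeq\Delta(\B_+,\B_3)*\Delta(\B_3,\B_2)*\delta_v,\qquad X'\simeq\nabla(\B_+,\B_3)*\Delta(\B_3,\B_2)*\delta_v .\]

Convolution with $\Delta(\B_3,\B_2)$ identifies sheaves on $\P'$ with extensions by zero from $\P'\B_2$. By the choice of the Borel subgroups, $\P'\B_2$ is closed in $\P'\P_{vy}$, and $\B_+\B_2$ is closed in $\P_{x_+}\P_{vy}$. So $X'$ is obtained from a sheaf on $\P_{x_+}\dot v\P_y$ by $*$-extension to $\P'\dot v\P_y$, followed by extension by zero. Moreover, the cone of the natural map $X\to X'$ is supported on the boundary of $\P_{x_+}\dot v\P_y$ in $\P'\dot v\P_y$. By \eqref{eq:closure}, this cone lies in the span of the predecessors of $\A_v$ in its cluster.

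Now let $v'$ be another double coset in the cluster. If $\dot v'\in\P'\dot v\P_y$, then $\Hom(\A_{v'},X')=0$ because $X'$ is a $*$-extension there. Otherwise \eqref{eq:closure}, applied to $(x_*,y)$, shows that $\P'\dot v'\P_y$ does not meet the support of $X'$, and again $\Hom(\A_{v'},X')=0$. Thus $X'$ is the required mutation.
\end{proof}

Inversion on $\G$, together with $(x,y)\mapsto(\bar y,\bar x)$ and $v\mapsto v^{-1}$, preserves the functions $z_v$, transport and standard systems. So the lemma also holds for anticlockwise half circles in $\bar y$ with $x$ real and fixed.

\begin{prop}\label{prop:monodromy}
There is a unique family of systems, one at each generic point of $\Omega$, which is preserved by all $\Theta_\gamma$ and is standard at the real points.
\end{prop}

\begin{proof}
Call a path between real points \emph{good} if it takes the standard system to the standard system. Good paths form a groupoid. For real $y$, the fibre of $\Omega$ over $y$ is the complement of a complexified real arrangement. Its fundamental groupoid on real points is generated by real paths and by the half circles of Lemma \ref{lem:wall}. So all paths in this fibre between real points are good. The same holds for fixed real $x$. In particular any two real points are joined by a good path.

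It remains to show that all loops at one real point are good. The second projection of $\Omega$ is a locally trivial fibration over a dense Zariski open set $O$ \cite{Ver}. Choose a real $(x,y)\in\Omega$ with $y\in O$. The slice $\{y'\in O\mid(x,y')\in\Omega\}$ is Zariski open in $O$, so its fundamental group maps onto $\pi_1(O)$. Therefore the loops in this slice and in the fibre over $y$ generate $\pi_1(\Omega|_O)$, which maps onto $\pi_1(\Omega)$. These loops are good.
\end{proof}

\begin{prop}\label{prop:eigen}
Let $\mathbf p_0=(x,y)\in V^\reg\times V^\reg$. Suppose that $\re x,\re y\in\a^\reg$ and that distinct values $z_i(\mathbf p_0)$ have distinct real parts. Consider the autoequivalence
\[\Phi(X):=\Delta_{\rho_x}^{-1}*F_*(X)*\Delta_{\rho_y}\]
of $\C(\mathbf p_0)$. At a generic point near $\mathbf p_0$, the system of Proposition \ref{prop:monodromy} satisfies $\Phi(\A_v)=\A_{F(v)}$ and $\Phi(E_v)\simeq E_{F(v)}$.
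\end{prop}

\begin{proof}
Let $O$ be a small ball around $\mathbf p_0$, and now call a cluster the set of all indices with a given value $z_i(\mathbf p_0)$. Inside $O$ the category $\C(\mathbf p)$ is constant, transport is trivial, and mutations occur only within clusters. By Proposition \ref{prop:monodromy}, the mutation along any loop in $O\cap\Omega$ fixes the system.

Suppose that consecutive components $\mathcal D_1,\dots,\mathcal D_r$ are fixed by the full twist. Then the half twist and its inverse have the same effect on them. The first leaves $\mathcal D_1$ unchanged, while the second replaces it by the left orthogonal of $\mathcal D_2,\dots,\mathcal D_r$ in their common span. So $\mathcal D_1$ is orthogonal to the others on both sides. By induction, all the $\mathcal D_j$ are mutually orthogonal.

Take $\mathbf p_1:=(x+sx_1,y+s'y_1)$, with $x_1,y_1$ general and $0<s'\ll s\ll1$. Group together the indices for which the linear forms $z_i(\cdot,y)$ coincide. Turning $s'$ once around $0$ performs a full twist on each group, so the components in a group are mutually orthogonal. Turning $s$ once around $0$ performs a full twist of the groups within each cluster, so these are mutually orthogonal too. Thus all mutations in $O$ are trivial, and the system is constant on the generic points of $O$. The same holds for $\zeta O=\phi O$.

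We have $z_{F(v)}(\phi\mathbf p)=z_v(\mathbf p)$, and $F_*$ respects transport and standard systems. By uniqueness, $F_*$ takes the system at $\mathbf p_1$ to the system at $\phi\mathbf p_1$, with $v$ replaced by $F(v)$. The latter equals the system at $\zeta\mathbf p_1$, as both points lie in $\zeta O$. Finally, the $z_i$ are constant along $s\mapsto\exp(is)\mathbf p_1$. So the system at $\zeta\mathbf p_1$ is obtained from the one at $\mathbf p_1$ by transport along $(\rho_x,\rho_y)$, with no mutation.
\end{proof}

\section{The endomorphism algebra}\label{sec:end}

For an $L$-module $J$ put $M_J:=(M\otimes J)^L$. The action of $\Br$ shows that $M_{{}^nJ}\simeq M_J$ for $n\in N$.

\subsection{An upper bound}

For $\F\in\H(\B,F\B)$, let $\ch_\G(\F)$ be the complex of $G$-modules $R\Gamma_c(\G/\wt\B,\mathcal L^*\F)$, where $\mathcal L(g)=g^{-1}F(g)$. Define $\ch_\L$ in the same way.

Fix $(x,y)$ as in Proposition \ref{prop:eigen}. Such a pair exists, since we may change the phases of $x$ and $y$. Let $\B=\B_\L\U_x$, and let $E_1,\dots,E_m$ be a basis of the part of $\C(x,y)$ with left Borel subgroup $\B$. For $X$ in this category, write $E_j*c_j(X)$ for its $j$-th graded piece.

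\begin{lem}\label{lem:trace}
For $\F\in\H(\B,F\B)$, the complex of $L$-modules $(R\Gamma_c(\Y_y)\otimes\ch_\G\F)^G$ has a finite filtration whose subquotients are, up to shift,
\[\ch_\L\big(c_j(\F*F_*(E_j)*\Delta_{\rho_y})\big),\qquad j=1,\dots,m.\]
\end{lem}

\begin{proof}
We write $\int$ for direct image with compact support, and we ignore shifts. Put $\U:=\U_y$. Let $\mathcal J$ be the convolution of the constant sheaves on the sets $\U_{s_{j-1}}\U_{s_j}$, for a subdivision of $\rho_y$. It is a sheaf on $\U\backslash\G/F\U$, equivariant for conjugation by $\L$, and $R\Gamma_c(\Y_y)=\int_{\G/\U}\mathcal L^*\mathcal J$.

We work with sheaves $K(z,z')$ on the stack $(\wt\B\backslash\G/\U)\times^\L(\U\backslash\G/F\wt\B)$. For $E\in\H(\B,\B_j\U)$, $E'\in\H(\B_j\U,F\B)$ and $X\in\H(F\B,\B'\U)$, define
\begin{align*}
K_0(z,z')&:=\int_{u\in\U}\F(zuz'),&(E\boxtimes E')(z,z')&:=\int_{l\in\L/\wt\B_j}E(zl)\otimes E'(l^{-1}z'),\\
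(K\circ X)(z)&:=\int_{z'}K(z,z')\otimes X(z'^{-1}),&\tau(K)&:=\int_{(z,z')}K(z,z')\otimes\mathcal J(z'F(z)).
\end{align*}
In $K\circ X$ the integral is over $\U\backslash\G/F\wt\B$. In $\tau(K)$ it is over $\G\times\G$ modulo $(z,z')\mapsto(bzu,u'z'F(b)^{-1})$, and the result carries an action of $L$. Base change and the projection formula give
\begin{align}
K_0\circ X&\simeq\F*X,&(E\boxtimes E')\circ X&\simeq E*(E'*X)|_\L,\label{eq:act}\\
\tau(K_0)&\simeq(R\Gamma_c(\Y_y)\otimes\ch_\G\F)^G,&\tau(E\boxtimes E')&\simeq\ch_\L\big((E'*F_*(E)*\Delta_{\rho_y})|_\L\big).\label{eq:tau}
\end{align}
For the first formula in \eqref{eq:tau}, use the $G$-torsor $(g_1,g_2)\mapsto(g_2^{-1}g_1,g_1^{-1}F(g_2))$. For the second, replace $(zl,l^{-1}z')$ by $(z,z')$. The argument of $\mathcal J$ then becomes $\L$-conjugate to $z'F(z)\mathcal L(l)^{-1}$, and integration over $(z,z')$ gives the stalk of $E'*F_*(E)*\Delta_{\rho_y}$ at $\mathcal L(l)$.

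Let $\iota$ be the inclusion of $\P_y$ in $\G$. The left adjoint of $c\mapsto E_j*c$ is $X\mapsto\iota^*(E_j^\vee*X)$, where $E_j^\vee$ is the appropriate dual. The unit of this adjunction is built from the coevaluation of $E_j$ and restriction to $\P_y$. It can therefore be applied to the first variable of $K$, and it commutes with $K\mapsto K\circ X$. Starting from $K_0$, we obtain triangles
\[K_j\to K_{j-1}\to E_j*\iota_*\iota^*(E_j^\vee*K_{j-1})=E_j\boxtimes E_j'\]
for certain objects $E_j'$. Applying $\circ X$ turns this tower into the filtration of $\F*X$ given by the basis. Hence $K_m\circ X=0$ for all $X$, and $(E_j'*X)|_\L\simeq c_j(\F*X)$ by \eqref{eq:act}.

Take for $X$ the standard object of a cell $F\B\dot w\B'\U$, with $\B'=\L\cap{}^{w^{-1}}F\B$. Then $K_m\circ X$ is the restriction of $K_m$ to $z'=\dot w^{-1}$. So $K_m=0$. Now apply $\tau$ to the tower and use \eqref{eq:tau}.
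\end{proof}

\begin{prop}\label{prop:bound}
For every $\lambda\in\irr(L)$ we have $\dim\End_G(M_\lambda)\leq|W_\lambda|$. If equality holds, then $\Hom_G(M_\mu,M_\lambda)=0$ for all $\mu\in\irr(L)$ not conjugate to $\lambda$.
\end{prop}

\begin{proof}
Let $J$ be the total compactly supported cohomology of the Deligne--Lusztig variety $\{l\U_{\B_\L}\mid\mathcal L(l)\in\U_{\B_\L}F\U_{\B_\L}\}$ of $\L$. Put $\nabla:=\nabla(\B_\L,F\B_\L)$ and $\F:=\nabla*\Delta_{\rho_x}^{-1}$. The map $\mathcal L$ is smooth and $\G/\wt\B$ is proper, so $\ch$ commutes with duality up to shift. Hence $\ch_\L\nabla$ has total cohomology $J^*$. By transitivity of Deligne--Lusztig varieties, $\ch_\G\F$ has total cohomology $M_J^*$. So the complex of Lemma \ref{lem:trace} has total cohomology $\Hom_G(M_J,M)$.

Take a basis made of bases of the $\A_v$ of Proposition \ref{prop:eigen}. If $E_j\in\A_v$, then
\[\F*F_*(E_j)*\Delta_{\rho_y}=\nabla*\Phi(E_j)\in\A_{F(v)}.\]
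So $E_j$ contributes only if the double coset of $v$ is $F$-stable. In that case $\L\dot v\L$ contains some $n\in G$, by Lang's theorem. The tori $\S$ and ${}^n\S$ then lie in a common maximal torus, so they are equal by the maximality of $\S$. Thus $v$ normalises $W_\L$, and the $F$-stable double cosets correspond bijectively to the elements of $W$.

Such a double coset gives one basis element, a summand of $E_v$. As $\Phi(E_v)\simeq E_v*\delta_{v^{-1}F(v)}$, its coefficient is $\delta_v^{-1}*\nabla*\delta_{F(v)}$. Write $\dot v=nl_1$ with $l_1\in\L$. The substitution $l\mapsto nll_1^{-1}n^{-1}$ identifies $\ch_\L$ of this coefficient with the conjugate of $\ch_\L\nabla$ by $n^{-1}$. Therefore
\[\dim\Hom_G(M_J,M_\lambda)\leq\sum_{w\in W}\dim\Hom_L({}^wJ,\lambda).\]

Add these inequalities over enough pairs $(\T,\B_\L)$ that each $\mu\in\irr(L)$ occurs in the sum of the modules $J$, say with multiplicity $h_\mu>0$. This is possible by \cite[Corollary 7.7]{DL}. We obtain
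\[\sum_\mu h_\mu\dim\Hom_G(M_\mu,M_\lambda)\leq|W_\lambda|\sum_{\mu\in W\lambda}h_\mu .\]
Both claims follow, since $M_\mu\simeq M_\lambda$ for $\mu\in W\lambda$.
\end{proof}

\subsection{Congruences}

Write $\Lef(b)$ for the alternating trace of an automorphism $b$ on $H^*_c(\Y)$.

\begin{lem}\label{lem:cong}
\begin{enumerate}
\item[(i)] For $b\in\Br$ we have $\Lef(b)/|G|\in\Zl$. For $b=l\pi$, with $l\in L$ and $\pi\in\Pi$, this number is congruent modulo $\ell^a$ to $1$ if $l=1$, and to $0$ otherwise.
\item[(ii)] For $\chi\in\irr(G)$ we have $\sum_i(-1)^i\langle\chi,H^i_c(\Y)\rangle\equiv\chi(1)\pmod{\ell^a}$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that an $\ell$-group $A$ acts on a variety, with stabilisers of order at most $m$. Then every automorphism commuting with $A$ has Lefschetz number divisible by $|A|/m$. Indeed, stratifying by stabilisers reduces this to free actions. For these the cohomology complex is perfect over $\Zl A$ \cite[Proposition 3.5]{DL}, so the trace is divisible by $|A|$. The stabilisers in $G$ of points of $\Y$ are $p$-groups. Hence a Sylow $\ell$-subgroup $Q$ of $G$ acts freely, which gives the first claim.

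For $y\in\Y$ put $Z_y:=\{z\in Z\mid yz\in Gy\}$. Suppose that no root outside $\L$ is trivial on $Z_y$. A Sylow $\ell$-subgroup of the stabiliser of $y$ in $G\times Z$ is the graph of a homomorphism $\beta:Z_y\to G$. The group $Z_y$ acts on each coset $y_s$ by $g\mapsto\beta(z)gz^{-1}$. It has a unique fixed point $g_s$, since its order is prime to $p$ and it has no non-trivial fixed point on $\U_s$. For $|s-s'|\leq\pi$, the element $g_s^{-1}g_{s'}$ is a fixed point of $Z_y$ on $\U_s\U_{s'}$, so it is $1$. Thus $g_s$ is a constant $g$, and $F(g)=g$. So $y$ lies in the free $G$-orbit $\Y_0$ of the family $(\U_s)$. By Lemma \ref{lem:Z}, it follows that $|Z:Z_y|\geq\ell^a$ for all $y\notin\Y_0$.

The family $(\U_s)$ is invariant under transport. So $l\pi$ acts on $\Y_0\simeq G$ as right multiplication by $l^{-1}$. On $\Y\setminus\Y_0$, the group $Q\times Z$ commutes with $l\pi$ and has stabilisers of order at most $|Z|/\ell^a$. This proves (i).

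In (ii), the orbit $\Y_0$ contributes $\chi(1)$. On the stratum where $Z_y=Z'<Z$, the multiplicity of $\chi$ is the degree of a virtual character of $Z$. This virtual character vanishes outside $Z'$ by \cite[Theorem 3.2]{DL}. So its degree is divisible by $|Z:Z'|$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

Let $\lambda\in\irr_{\ell'}(L)$ have an extension $\wt\lambda$ to $N_\lambda$. Then $M_\lambda=(M\otimes\wt\lambda)^L$ carries an action of
\[B_\lambda:=\Br_\lambda/L=\pi_1(V^\reg/W_\lambda).\]
For $H\in\mathfrak H$ put $m_H:=|W_H\cap W_\lambda|$, and let $\sigma_H\in B_\lambda$ be a positive meridian around the image of $H$. Its $m_H$-th power is a meridian in $\Pi$. The following is the precise form of Theorem \ref{C}.

\begin{theo}\label{thm:hecke}
The algebra $\End_G(M_\lambda)$ has dimension $|W_\lambda|$ and is spanned by $B_\lambda$. In particular it preserves the cohomological degree. For $H\in\mathfrak H$, the minimal polynomial of $\sigma_H^{-1}$ on the analogous module for $\L_H$ is
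\[\prod_{\xi^{m_H}=1}(X-\xi x_{H,\xi}),\qquad\text{with }x_{H,\xi}\in1+\ell^a\overline{\mathbb Z}_\ell,\]
and this polynomial annihilates $\sigma_H^{-1}$ on $M_\lambda$.
\end{theo}

\begin{proof}
Let ${\rm tr}$ be the alternating trace on $M_\lambda$, multiplied by $|L|/(|G|\lambda(1))$. For $b\in\Br_\lambda$ we have
\[{\rm tr}(b)=\frac1{\lambda(1)}\sum_{l\in L}\frac{\Lef(lb)}{|G|}\,\wt\lambda(lb).\]
If $b\in\Pi$, this is congruent to $1$ modulo $\ell^a$ by Lemma \ref{lem:cong}. Suppose that $b$ has image $w\neq1$ in $W$. The summands are constant on the $Z$-conjugacy classes in $Lb$, and these have size $|[Z,w]|$. So ${\rm tr}(b)\equiv0\pmod{\ell^a}$ by Lemma \ref{lem:Z}.

Choose lifts $b_w\in B_\lambda$ of the elements $w\in W_\lambda$. The matrix $({\rm tr}(b_w^{-1}b_{w'}))$ is congruent to the identity, so the operators $b_w$ are linearly independent. By Proposition \ref{prop:bound} they form a basis of $\End_G(M_\lambda)$. The same matrix shows that any $b\in B_\lambda$ with image $w$ has integral coordinates in this basis, congruent modulo $\ell^a$ to those of $b_w$.

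Apply this to $\L_H$, for which $B_\lambda$ is generated by $\sigma_H$. Multiplication by $\sigma_H^{-1}$ on the endomorphism algebra has a matrix congruent to a cyclic permutation matrix. So its minimal polynomial is congruent to $X^{m_H}-1$ modulo $\ell^a$. As $\ell\nmid m_H$, Hensel's lemma gives the stated roots. The last claim follows from \eqref{eq:trans}.
\end{proof}

\section{Deforming to the normaliser}\label{sec:def}

We now assume the hypotheses of Theorem \ref{B} and use two published results.
\begin{itemize}
\item There is a Sylow $\ell$-subgroup $Q$ of $G$ with $N_G(Q)\leq N$ \cite[Theorem 5.14]{Mal07}. This is the only reason for the exclusions at $\ell=3$.
\item Every $\lambda\in\irr(L)$ extends to $N_\lambda$ \cite{Spa09,Spa10}.
\end{itemize}
The order formula shows that $\S\neq1$, so $N<G$. By Sylow's theorem in $N$, the torus $\S$ is the only Sylow $\Phi_e$-torus normalised by $Q$.

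\subsection{Automorphisms}

Every automorphism of $G$ is induced by a bijective endomorphism of $\G$ commuting with $F$, which is unique up to powers of $F$ (see \cite[Section 2.1]{Ros}). Let $\wt\Gamma$ be the group generated by those endomorphisms that stabilise $Q$. Then $\Gamma=\wt\Gamma/\langle F\rangle$, and $\wt\Gamma$ stabilises $\S$ and $N$. An element $u\in\wt\Gamma$ acts on $V$ by a map defined over $\mathbb Q(\zeta)$. This map is $q^{\deg u}$ times a map of finite order, where $\deg:\wt\Gamma\to\frac1{2f}\mathbb Z$ is a homomorphism with $\deg F=1$.

Consider the group of triples $(n,u,\gamma)$, with $(n,u)\in N\rtimes\wt\Gamma$ and $\gamma$ a homotopy class of paths from $x_0$ to $nux_0$. Let $\wh\Br$ be its quotient by the central subgroup generated by $(1,F,\rho_{x_0})$. Here we join $\zeta x_0$ to $Fx_0=q\zeta x_0$ by a ray. Then $\wh\Br$ is an extension of $\wh N$ by $\Pi$ and contains $\Br$. Put
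\[\mathcal D:=\{(g,b)\in\wh G\times\wh\Br\mid g\text{ and }b\text{ have the same image in }\Gamma\}.\]
Let the pair $((h,u),(n,u,\gamma))$ act on $\Y$ by $y\mapsto h\,u(y)\,n^{-1}$, followed by transport back along $\gamma$. This is well defined because $F$ equals transport along $\rho_{x_0}$. So $M$ is a $\mathcal D$-module defined over $\Ql$.

Each $c\in C$ can be written as $(h,{\rm ad}(h)^{-1})$ with $h\in N$. Using the constant path, $C$ lifts to a finite subgroup of $\wh\Br$ centralising $\Br$. The pair $(c,c)$ acts trivially on $\Y$.

Let $K$ be a sufficiently large finite extension of $\Ql$, and let $\R:=K\langle t\rangle$ be the ring of analytic functions on the closed unit disc. It is a principal ideal domain. The group
\[\mathcal U:=\{r\in\R^\times\mid r(0)=1\}\]
is torsion-free and uniquely divisible by integers prime to $\ell$. As $\ell$ is odd, $x^t:=\exp(t\log x)$ lies in $\mathcal U$ whenever $x\equiv1\pmod\ell$.

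\begin{lem}\label{lem:char}
Let $\Pi\leq\Br'\leq\wh\Br$. Let $(x_H)_{H\in\mathfrak H}$ be elements of $K$ congruent to $1$ modulo $\ell^a$ and constant on $\Br'$-orbits. Then some homomorphism $\Br'\to\mathcal U$ sends each meridian of $H$ in $\Pi$ to $x_H^t$.
\end{lem}

\begin{proof}
For an orbit $\mathcal O$, let $\alpha_{\mathcal O}$ be a product of equations over $\mathbb Q(\zeta)$ for the hyperplanes in $\mathcal O$. An element $(n,u,\gamma)$ stabilising $\mathcal O$ multiplies $\alpha_{\mathcal O}$ by a positive number times a root of unity in $\mathbb Q(\zeta,\sqrt p)$. This field is unramified at $\ell$. So the winding number of $\alpha_{\mathcal O}$ along $\gamma$ is a rational number with denominator prime to $\ell$. Subtract $|\mathcal O|\deg(u)/e$ from it. The result vanishes on $(1,F,\rho_{x_0})$ and defines a homomorphism $w_{\mathcal O}:\Br'\to f^{-1}\Zl$. By \eqref{eq:af}, the map
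\[b\mapsto\exp\Big(t\sum_{\mathcal O}w_{\mathcal O}(b)\log x_{\mathcal O}\Big)\]
takes values in $\mathcal U$, and it has the required property.
\end{proof}

\subsection{The deformation}

Let $\Lambda$ be the quotient of $\R\Br$ whose modules lie over $\irr_{\ell'}(L)$ and satisfy the following condition. For each $\lambda\in\irr_{\ell'}(L)$, write the $\lambda$-isotypic part as $\wt\lambda\otimes\varrho$, with $\varrho$ a $B_\lambda$-module. Then
\begin{equation}\label{eq:rel}
\prod_{\xi^{m_H}=1}(\sigma_H-\xi x_{H,\xi}^t)=0\quad\text{on $\varrho$, for all }H\in\mathfrak H .
\end{equation}
Changing $\wt\lambda$ multiplies $\sigma_H$ and the roots $\xi x_{H,\xi}^t$ by the same $m_H$-th root of unity, so $\Lambda$ does not depend on this choice. The parameters are defined by the cohomology of the varieties for the groups $\L_H$. Hence the defining ideal is stable under $\wh\Br$ and under $\Gal$, which acts on the coefficients of power series.

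Write $\Lambda_0$ and $\Lambda_1$ for the specialisations at $t=0$ and $t=1$. Then $\Lambda_0$ is the part of $KN$ lying over $\irr_{\ell'}(L)$. By Theorem \ref{thm:hecke}, $\Lambda_1$ acts on the part of $M^*$ lying over $\irr_{\ell'}(L)$.

\begin{prop}\label{prop:deform}
Let $\psi\in\irr_{\ell'}(N)$, and let $\mathcal P'$ be a projective representation of $\wh N_\psi$ associated with $\psi$, with factor set $\alpha$. There is a projective representation $\mathcal P'_t$ of $\wh\Br_\psi$ over $\R$, with factor set $\alpha$, which restricts to a $\Lambda$-module $\psi_t$ and specialises to $\mathcal P'$ at $t=0$. Its trace function is uniquely determined.

Moreover, $\psi\mapsto\psi_1$ is a bijection from $\irr_{\ell'}(N)$ onto the set of simple $\Lambda_1$-modules of dimension prime to $\ell$. For each $\lambda$, the quotient of $KB_\lambda$ by the relations \eqref{eq:rel} at $t=1$ has dimension at most $|W_\lambda|$.
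\end{prop}

\begin{proof}
We start with uniqueness. Take the $\alpha$-twisted group algebra of $\wh\Br_\psi$ over $K[t]/(t^j)$, and divide it by the relations of $\Lambda$. Modulo $t$ this algebra is semisimple. So a module which is free over $K[t]/(t^j)$ and has simple reduction is the projective cover of that reduction. Hence the traces of $\mathcal P'_t$ are determined modulo every power of $t$. The same argument applies to the subgroups considered below.

Next fix $\lambda\in\irr_{\ell'}(L)$. Let $R\trianglelefteq W_\lambda$ be generated by the reflections in $W_\lambda$, and let $N^\circ$ and $\Br^\circ$ be its preimages in $N$ and $\Br$. The reflecting hyperplanes of $R$ are the $H\in\mathfrak H$ with $m_H>1$. For the other $H$, relation \eqref{eq:rel} says that $\sigma_H$ is a scalar. After twisting by a character from Lemma \ref{lem:char}, we may take these scalars to be $1$. The representations of $\Br^\circ/L=\pi_1(V^\reg/R)$ satisfying \eqref{eq:rel} then become the modules for the Hecke algebra $\mathsf H$ of $R$ with parameters $\xi x_{H,\xi}^t$ \cite{BMR}. We use three facts about the generic Hecke algebra of $R$.
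\begin{itemize}
\item In characteristic zero it is free of rank $|R|$ (see \cite{Eti}). This gives the bound on the dimension.
\item It splits after adjoining $\mu$-th roots of the $x_{H,\xi}$, where $\mu$ is the number of roots of unity in the field of definition of $R$ \cite[Theorem 5.2]{Mal99}. Here $\mu$ divides ${\rm lcm}(2,e)$, so $x_{H,\xi}^{t/\mu}\in\R$.
\item A specialisation is semisimple if the $x_{H,\xi}$ generate a torsion-free group \cite[Theorem 3.5]{Rou08}. This holds at every point of the disc, since $1+\ell\overline{\mathbb Z}_\ell$ is torsion-free.
\end{itemize}
Over the open set where it is separable, a generically split algebra with regular base is a product of endomorphism algebras of vector bundles. By the last two facts, $\mathsf H$ is pulled back from such an open set. So $\mathsf H$ is a product of matrix algebras over $\R$.

Consequently each $\psi^\circ\in\irr(N^\circ\mid\lambda)$ deforms uniquely to a $\Br^\circ$-module $\psi^\circ_t$ satisfying \eqref{eq:rel}. At $t=1$ these give each simple such module exactly once. By uniqueness, this correspondence is equivariant for $\wh\Br_\lambda$.

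Now suppose that $\psi^\circ(1)$ is prime to $\ell$. Let $\wh N^\circ$ be the stabiliser of $(\lambda,\psi^\circ)$ in $\wh N$, with preimage $\wh\Br^\circ$. Choose a projective representation $\mathcal Q$ of $\wh N^\circ$ associated with $\psi^\circ$. The character $\det\psi_t^\circ/\det\psi^\circ:\Br^\circ\to\mathcal U$ is $\wh\Br^\circ$-invariant. By \eqref{eq:rel}, its value on a meridian in $\Pi$ has the form $x^t$ with $x\equiv1\pmod{\ell^a}$. Lemma \ref{lem:char} gives a character $\eta:\wh\Br^\circ\to\mathcal U$ agreeing with it on $\Pi$. As $\mathcal U$ is torsion-free, the two characters agree on $\Br^\circ$.

For $b\in\wh\Br^\circ$, an invertible intertwiner between $\psi_t^\circ$ and its conjugate by $b$ exists over $\R$, and it is unique up to $\R^\times$. Since $\mathcal U$ is uniquely divisible by $\psi^\circ(1)$, there is exactly one such intertwiner $\mathcal Q_t(b)$ with
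\[\mathcal Q_0(b)=\mathcal Q(b)\qquad\text{and}\qquad\det\mathcal Q_t(b)=\eta(b)\det\mathcal Q(b).\]
By this uniqueness, $\mathcal Q_t$ extends $\psi_t^\circ$ and has the same factor set as $\mathcal Q$.

Finally, choose $(\lambda,\psi^\circ)$ below $\psi$. Then $\psi^\circ(1)$ divides $\psi(1)$, so the above applies. By Clifford theory, $\mathcal P'$ is induced from $\mathcal Q\otimes\mathcal S$, where $\mathcal S$ is a projective representation of $(\wh N^\circ\cap\wh N_\psi)/N^\circ$. Define $\mathcal P'_t$ by inducing $\mathcal Q_t\otimes\mathcal S$. The stabilisers and factor sets at $t=1$ are the same as at $t=0$. So Clifford theory also shows that $\psi\mapsto\psi_1$ is a bijection as stated.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

Let $\lambda\in\irr_{\ell'}(L)$. By Theorem \ref{thm:hecke} and the bound in Proposition \ref{prop:deform}, the quotient of $\Qb B_\lambda$ by the relations \eqref{eq:rel} at $t=1$ is the full commutant of $G$ on $M_\lambda^*$. By Proposition \ref{prop:bound}, the constituents of $M_\lambda$ occur in no $M_\mu$ with $\mu\notin W\lambda$. Hence
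\[E\mapsto(M\otimes E)^\Br\]
is a bijection from the simple $\Lambda_1$-modules onto the set of irreducible constituents of the $M_\lambda$ with $\lambda\in\irr_{\ell'}(L)$.

If $E\mapsto\chi$, then $\chi$ occurs in $M$ in a single degree, with multiplicity $\dim E$. So $\chi(1)\equiv\pm\dim E\pmod\ell$ by Lemma \ref{lem:cong}. That lemma also shows that every $\chi\in\irr_{\ell'}(G)$ occurs in some $M_\lambda$ with $\ell\nmid\lambda(1)$. Together with Proposition \ref{prop:deform}, this gives a bijection
\[\irr_{\ell'}(N)\to\irr_{\ell'}(G),\qquad\psi\mapsto\chi:=(M\otimes\psi_1)^\Br .\]
It is $\Gamma\times\Gal$-equivariant, because $\psi_t$ is unique and $M$ is a $\mathcal D$-module defined over $\Ql$.

Given $\mathcal P'$, put $\mathcal P:=(M\otimes\mathcal P_1')^\Br$. This is a projective representation of $\mathcal D_\psi/\Br=\wh G_\chi$, associated with $\chi$ and with factor set $\alpha$. By the uniqueness in Proposition \ref{prop:deform}, the rule $\mathcal P'\mapsto\mathcal P$ commutes with $\wh N\times\Gal$ and with multiplication by scalar functions.

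For $c\in C$, the matrix $\mathcal P_t'(c)$ is scalar. The map $c\mapsto\mathcal P'_t(c)/\mathcal P'(c)$ is a homomorphism from a finite group to $\mathcal U$, hence trivial. As $(c,c)$ acts trivially on $M$, it follows that $\mathcal P(c)$ and $\mathcal P'(c)$ are the same scalar. So the rule is natural and Condition \ref{cond} holds.\qed

\section{The remaining simple groups}\label{sec:rest}

\subsection{Alternating groups}

The bijection below is the usual one given by cores and quotients. Galois action on it was studied in \cite{BN} for non-faithful characters. The use of Clifford algebras for spin characters follows Turull \cite{Tur92}.

\begin{prop}\label{prop:alt}
Condition \ref{cond} holds for $A_n$, where $n\geq8$ and $\ell\leq n$ is odd.
\end{prop}

\begin{proof}
Write $n=\ell w+r$ with $0\leq r<\ell$. Put $A:=C_\ell\rtimes C_{\ell-1}\leq S_\ell$ and $S':=(A\wr S_w)\times S_r$. This is the normaliser of the subgroup generated by the $\ell$-cycles in a Sylow $\ell$-subgroup, so it contains the Sylow normaliser. Let $Y$ be either Schur's double cover $\wt S_n$ or the preimage $\wt S'$ of $S'$. Let $\epsilon$ be the sign character of $Y$, with kernel $Y_0$.

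Call a set $\{\chi,\epsilon\chi\}\subseteq\irr(Y)$ a \emph{pair}. It is \emph{odd} if $\chi\neq\epsilon\chi$, and \emph{even} otherwise. If $\Gal$ stabilises a pair, then it permutes the two members (odd case) or the two constituents on $Y_0$ (even case) through a quadratic character. Call the corresponding class in $\Ql^\times/\Ql^{\times2}$ the \emph{discriminant}.

We show that all pairs are $\Gal$-stable, and that the pairs of degree prime to $\ell$ of the two groups correspond bijectively, preserving faithfulness, parity and discriminant. This gives compatible equivariant bijections for $Y$ and $Y_0$. Then (i)--(iii) of Condition \ref{cond} hold with $\wt S_n$ and $\wt S'$ in place of $\wh X$ and $\wh N$, using ordinary representations. By \cite[Theorem 2.9]{NSV} this suffices, as $\wt S_n$ induces all automorphisms of $2.A_n$. We refer to \cite{Ols} for cores, quotients and degree formulas. Put $h^*:=(-1)^{(h-1)/2}h$ for odd $h$.

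\emph{Non-faithful characters.} The group $A$ has $\ell-1$ linear characters, which $\epsilon$ exchanges in pairs, and one character $\vartheta$ of degree $\ell-1$. All are realised over $\Ql$, and hence so are all characters of $S'$. The latter are labelled by a partition $\kappa$ of $r$ and partitions $\lambda^0,\dots,\lambda^{\ell-1}$ of total size $w$. We attach the middle one, $\mu:=\lambda^{(\ell-1)/2}$, to $\vartheta$, and attach $\lambda^i$ and $\lambda^{\ell-1-i}$ to linear characters exchanged by $\epsilon$. Match this label with the partition $\lambda$ having core $\kappa$ and quotient $(\lambda^i)$. By the hook formula, this gives a bijection on characters of degree prime to $\ell$. It commutes with multiplication by $\epsilon$. Odd pairs have trivial discriminant on both sides.

Let $\lambda$ be self-conjugate. By Frobenius' formula, its discriminant is $d(\lambda):=\prod h^*$, the product being over the diagonal hook lengths. On the local side, the discriminant is the square of a $\Ql$-rational operator intertwining the representation with its twist by $\epsilon$. This square is multiplicative in outer tensor products and is preserved by induction.
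\begin{itemize}
\item The factor $S_r$ contributes $d(\kappa)$.
\item For $\vartheta$ the operator is a Gauss sum, with square $\ell^*$. So the middle factor contributes $(\ell^*)^{|\mu|}d(\mu)$. Up to squares, this is the product of the $(\ell h)^*$ over the diagonal hook lengths $h$ of $\mu$.
\item For $\lambda^i$ and $\lambda^{\ell-1-i}$, the operator comes from the involution exchanging two sets of $\ell|\lambda^i|$ points. Its square is the sign $(-1)^{|\lambda^i|}$ of that involution.
\end{itemize}
The diagonal hook lengths of $\lambda$ divisible by $\ell$ are $\ell$ times those of $\mu$. The others reduce to those of $\kappa$ in $\sum_{i<(\ell-1)/2}|\lambda^i|$ steps. Each step replaces some $h$ by $h-2\ell$, or deletes two lengths with sum $2\ell$. In both cases $\prod h^*$ is multiplied by $-1$ modulo squares. So the two discriminants agree.

\emph{Faithful characters.} Let $\Cl\langle c_1,\dots,c_k\rangle$ be the Clifford algebra of a diagonal form over $\Ql$, and put $\Cl_n:=\Cl\langle1,\dots,1\rangle$, with generators $v_1,\dots,v_n$. A graded central simple algebra has a parity and a discriminant. Together these form an invariant which is additive under graded tensor products and preserved by graded Morita equivalence. For a Clifford algebra the invariant depends only on the Witt class of the form \cite[Chapters IV and V]{Lam}. We denote it by $[c_1,\dots,c_k]$.

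The elements $(i,j)(v_i-v_j)$ of $\Cl_n\rtimes S_n$ anticommute with the $v_k$ and have square $-2$. So for $S''\in\{S_n,S'\}$, the algebra $\Cl_n\rtimes S''$ is the graded tensor product of $\Cl_n$ with a twisted group algebra of $S''$. After rescaling its odd part by $\sqrt2$, this twisted group algebra is the faithful part of $\Ql Y$. The rescaling is the same for both groups. It therefore suffices to show that the graded simple components of $\Cl_n\rtimes S''$ are central, and to compare their invariants.

For $S_n$ the components are labelled by strict partitions $\lambda=(\lambda_1,\dots,\lambda_k)$. By Schur's character formula they are central, and the corresponding component of the twisted group algebra has parity $n-k$ and discriminant $(-1)^{\lceil(n-k)/2\rceil}\prod\lambda_i$. Equivalently, the component of $\Cl_n\rtimes S_n$ has invariant $[\lambda_1,\dots,\lambda_k]$.

Next we decompose $\Cl_\ell\rtimes A$ according to the characters of the lift of $C_\ell$ to the twisted group algebra. The non-trivial characters give one component. In the twisted group algebra it is a crossed product of $\Ql(\mu_\ell)$ by $C_{\ell-1}$, which is even of discriminant $\ell^*$. After tensoring with $\Cl_\ell$, its invariant is $[\ell]$.

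The trivial character gives $\Cl_\ell\rtimes C_{\ell-1}$. Over $\Ql$, the permutation module of $C_{\ell-1}$ on $\ell$ points is the orthogonal sum of the sign line and a hyperbolic space $D\oplus D^*$, with $D$ a submodule. Here we use that the fixed plane $\langle1,\ell-1\rangle$ is hyperbolic. So this algebra is the graded tensor product of $\End(\bigwedge D)$ with an algebra generated by an odd element $v$ and an even element $c$, where $v^2\in\Ql^\times$, $cv=-vc$ and $c^{\ell-1}=1$. The latter is a product of $(\ell-1)/2$ copies of $\End(\Ql^{1|1})$.

We may pass to a field extension in which $\Ql$ is algebraically closed and which splits the Brauer class of the first component. This affects neither centrality nor the comparison of invariants. Then $\Cl_n\rtimes S'$ is graded Morita equivalent to
\[\Big(\big(\Cl\langle\ell\rangle\times\Ql^{(\ell-1)/2}\big)\wr S_w\Big)\otimes(\Cl_r\rtimes S_r).\]
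Its components are central. They are labelled by strict partitions $\mu$ and $\kappa$, with $|\kappa|=r$, and partitions $\lambda^1,\dots,\lambda^{(\ell-1)/2}$, with $|\mu|+\sum|\lambda^i|=w$. The invariant of such a component is
\[[\ell\mu_1,\ell\mu_2,\dots,\kappa_1,\kappa_2,\dots].\]

Match this label with the strict partition $\lambda$ having bar core $\kappa$ and bar quotient $(\mu,\lambda^1,\dots)$. By the bar formula, this is a bijection on pairs of degree prime to $\ell$. The parts of $\lambda$ divisible by $\ell$ are the $\ell\mu_j$. The other parts reduce to $\kappa$ by repeatedly subtracting $\ell$ from a part or deleting two parts with sum $\ell$. The first operation preserves the square class, and the second removes a hyperbolic plane. So the invariants agree.
\end{proof}

\subsection{Sylow subgroups of prime order}

\begin{prop}\label{prop:cyclic}
Let $X$ be the universal covering group of a non-abelian simple group $S$, and let $\ell$ be odd. If $|Q|=\ell$ and $\ell\nmid|{\rm Out}(S)|$, then Condition \ref{cond} holds with $N=N_X(Q)$.
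\end{prop}

\begin{proof}
Let $\mathcal O$ be the ring of integers of a large finite Galois extension $K$ of $\Ql$. Put
\[\mathcal D:=\{(g,n)\in\wh X\times\wh N\mid gn^{-1}\in X\}\big/\{(c,c)\mid c\in C\}.\]
This group acts on $\mathcal OX$, and the image of $X\times N$ is a normal subgroup of index prime to $\ell$. Let $M$ be the non-projective part of the $\mathcal D$-module $\mathcal OX$, and let $P\to M$ be its projective cover. These restrict to the non-projective part and its projective cover for $X\times N$. The bimodule $M$ induces a stable equivalence between $\mathcal ON$ and the sum of the blocks of $X$ of positive defect.

We use Rouquier's theorem on cyclic blocks (\cite{Rou98}, see also \cite[Section 11.12]{Lin}). In each block, the indecomposable summands of $P$ correspond to the edges of the Brauer tree. Let $P'$ be the sum of those whose distance from the exceptional vertex has the appropriate parity. Then $P'\to M$ is a Rickard complex. If the exceptional multiplicity is $1$, any vertex may be taken as exceptional. In that case adjacent characters have degrees that are opposite and non-zero modulo $\ell$, so $\Gamma\times\Gal$ inverts no edge. The stabiliser of the block therefore fixes a vertex.

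We may thus choose the exceptional vertices equivariantly. Then $P'\to M$ is a complex of $\mathcal D$-modules with $\Gal$-invariant virtual character. Its homology $M'$ over $K$ restricts on $X\times N$ to $\bigoplus\chi\otimes\overline\psi$, where the sum runs along a bijection $\irr_{\ell'}(X)\to\irr_{\ell'}(N)$. Each summand lies in a single degree, so the virtual character determines $M'$. Hence $M'$ is $\Gal$-stable. The bijection is therefore equivariant, and $\mathcal P'\mapsto(M'\otimes\mathcal P')^N$ is a natural rule.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

Let $\ell\geq5$, and let $S$ be a non-abelian simple group of order divisible by $\ell$. Suppose first that $S$ is not sporadic, is not the Tits group and has no exceptional Schur multiplier. Then Condition \ref{cond} holds in each of the following cases:
\begin{itemize}
\item for alternating groups, by Proposition \ref{prop:alt};
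\item for groups of Lie type in characteristic $\ell$, by \cite{Ruh,Joh1};
\item for Suzuki and Ree groups, by \cite{Joh2};
\item for all other groups of Lie type, by Theorem \ref{B}.
\end{itemize}
Now let $\ell\geq17$ and let $S$ be one of the excluded groups. Then $S$ is sporadic, $F_4(2)$ or ${}^2E_6(2)$. In each case the universal covering group has Sylow $\ell$-subgroups of order $\ell$, and $|{\rm Out}(S)|$ divides $6$ \cite{Atlas}. So Proposition \ref{prop:cyclic} applies. Both statements now follow from \cite[Theorem A]{NSV}.\qed

\end{document}
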